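\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title{Area minimizing surfaces of infinite density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{49Q05 (49Q15, 53A10, 53C38)}

\begin{abstract}
We show that surfaces minimizing an elliptic area functional need not have finite density. For every $m\geq 2$ and $\alpha\in(0,m)$ we construct a real analytic, translation invariant elliptic integrand and an $m$--dimensional minimizer with real analytic boundary and a single singular point, such that the area in the ball of radius $r$ about this point is comparable to $r^\alpha$. For $m=2$ the minimizer is an embedded disc, and the corresponding conformal solution of Plateau's problem is constant on an open set. We also obtain a minimizer with an isolated singular point of infinite genus. The examples come from a general theorem which realizes foliations of closed manifolds by self-similar families of calibrated submanifolds.
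\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}
The existence theory for area minimizing surfaces now reaches far beyond Riemannian geometry. The classical results on discs \cite{Mor48}, on surfaces of higher genus \cite{Jos85}, and on surfaces with prescribed action on fundamental groups \cite{SY79, SU82} have been extended to proper metric spaces with a local quadratic isoperimetric inequality by Lytchak--Wenger \cite{LW17}, Fitzi--Wenger \cite{FW21}, and Soultanis--Wenger \cite{SW}. The regularity theory has not followed. In a Riemannian manifold the minimizers are branched immersions, and their area in a small ball of radius $r$ is comparable to $r^2$. In a metric space they are only known to be H\"older continuous. Answering questions from \cite{LW18}, Creutz--Romney \cite{CR23} constructed metric spaces in which minimal discs have large branch sets. These spaces are not smooth, and one would like to know how much of the classical picture survives when the area is smooth but not Euclidean.

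The Hausdorff area of a surface in a normed space is the integral of a function of its tangent plane, and this function has a convex extension to $2$--vectors by a theorem of Burago--Ivanov \cite{BI12}. The standard framework for functionals of this kind is that of elliptic integrands, due to Almgren \cite{Alm68}. Let $\G=\G(m,N)\subset\Lambda_m\R^N$ be the set of unit simple $m$--vectors, that is, the Grassmannian of oriented $m$--planes.

\begin{defn}\label{def:integrand}
An integrand is a continuous even function $\Phi\colon\G\to(0,\infty)$. It is $c$--convex if $\Phi-c$ is the restriction to $\G$ of a convex, positively $1$--homogeneous function on $\Lambda_m\R^N$. It is uniformly polyconvex if it is $c$--convex for some $c>0$.
\end{defn}

Uniformly polyconvex integrands are elliptic in the sense of Almgren and Federer, see Section~\ref{sec:prelims}. For an $m$--dimensional integral current $T$ in $\R^N$ we set $\Phi(T):=\int\Phi(\vec T)\,d\|T\|$. We call $T$ \emph{$\Phi$--minimizing} if $\Phi(T)\leq\Phi(S)$ for all integral currents $S$ with $\partial S=\partial T$. If $\Phi$ is smooth and elliptic then minimizers exist and have a dense set of regular points, see \cite{Alm68} and \cite[Chapter 5]{Fed69}.

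Nearly everything else that is known about minimizers of the Euclidean area starts from the monotonicity formula, see the survey \cite{DL}. This formula bounds the density ratios $r^{-m}\|T\|(B(x,r))$ from above and thereby makes blow-up arguments possible. Allard \cite{All74} showed that it is special to the Euclidean area, up to linear changes of coordinates. For a general integrand, the isoperimetric inequality and comparison with cones only yield
\begin{equation}\label{eq:known-bounds}
 C^{-1}r^m\leq \|T\|(B(x,r))\leq Cr^{\alpha_0},\qquad \alpha_0:=m\cdot\frac{\min\Phi}{\max\Phi},
\end{equation}
for $x\in\spt T\setminus\spt\partial T$ and small $r>0$. In codimension one the upper bound holds with exponent $m$, because $T$ decomposes into boundaries of sets; see \cite{SSA77} for the resulting regularity theory and \cite{DR26, Pham} for recent work. To our knowledge, it has been open whether minimizers of smooth elliptic integrands in higher codimension have finite density. In the present article we show that they need not, even if all data are real analytic.

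\subsection{Minimizers of infinite density}
Our main result says that every exponent left open by \eqref{eq:known-bounds} occurs.

\begin{thm}\label{thm:density}
Let $m\geq 2$ and $0<\alpha<m$. There exist $N$, a real analytic, uniformly polyconvex integrand $\Phi$ on $\G(m,N)$, and a $\Phi$--minimizing integral current $T$ in $\R^N$ with the following properties.
\begin{enumerate}
 \item[(i)] The boundary of $T$ is an embedded real analytic $(m-1)$--torus $\Gamma\subset\R^N\setminus\{0\}$ with multiplicity one.
 \item[(ii)] The set $\spt T\setminus\{0\}$ is an embedded real analytic submanifold with boundary $\Gamma$. It is diffeomorphic to $\Gamma\times[0,\infty)$, and $T$ has multiplicity one on it.
 \item[(iii)] There is $C\geq 1$ such that
 $$C^{-1}r^\alpha\leq\|T\|(B(0,r))\leq Cr^\alpha\quad\text{for all $0<r\leq 1$.}$$
\end{enumerate}
\end{thm}

In particular, $T$ has infinite density at the origin, and no sequence of blow-ups of $T$ at the origin has locally bounded mass. Thus ellipticity implies no substitute for the monotonicity formula that would bound density ratios, not even up to a multiplicative constant and not even for absolute minimizers. The varifold induced by $T$ shows the same for $\Phi$--stationary integral varifolds.

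When $m=2$ the support of $T$ is an embedded topological disc, and the example also concerns the parametric problem. Let $\D$ be the unit disc. Given a Jordan curve $\Gamma\subset\R^N$, let $\Lambda(\D,\Gamma)$ be the set of maps $w\in W^{1,2}(\D,\R^N)$ whose trace is a weakly monotone parametrization of $\Gamma$. Extend $\Phi$ homogeneously to all simple $2$--vectors and set $\Phi(w):=\int_\D\Phi(\partial_1w\wedge\partial_2w)$. A \emph{solution of Plateau's problem} is a weakly conformal map which minimizes $\Phi$ in $\Lambda(\D,\Gamma)$. Hildebrandt--von der Mosel \cite{HvdM03} proved that solutions exist and are H\"older continuous in the interior.

\begin{thm}\label{thm:plateau}
There exist a real analytic, uniformly polyconvex integrand on some $\G(2,N)$, a real analytic Jordan curve $\Gamma\subset\R^N$, a number $\rho\in(0,1)$, and a solution $v\in\Lambda(\D,\Gamma)$ of Plateau's problem such that $v$ is continuous on $\overline\D$, is constant on $\{|z|\leq\rho\}$, and restricts to a real analytic embedding of $\{\rho<|z|\leq1\}$.
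\end{thm}

So unique continuation fails for least area discs, and the collapsing phenomenon found in \cite{CR23} occurs for a real analytic, translation invariant area functional.

Two-dimensional minimizers of the Euclidean area have locally finite topology in the interior, by a theorem of Chang \cite{Cha88}. This fails too, even at points of finite density.

\begin{thm}\label{thm:genus}
There exist a real analytic, uniformly polyconvex integrand $\Phi$ on some $\G(2,N)$ and a $\Phi$--minimizing integral current $T$ of multiplicity one, bounded by a real analytic Jordan curve, such that $\spt T\setminus\{0\}$ is an embedded real analytic surface which has infinite genus in every neighborhood of $0$. The density ratios of $T$ at $0$ are bounded.
\end{thm}

The dimension $N$ in these theorems is large and we do not estimate it. We do not claim that $\Phi$ is close to the Euclidean area, nor that it is the Hausdorff area of a norm. Whether densities are finite in these two special cases remains open.

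\subsection{Calibrated realizations of foliations}
The three theorems follow from one construction. Let $M$ be a closed real analytic manifold with an oriented real analytic foliation of dimension $m\geq2$. We allow $m=\dim M$. Let $\tilde M\to M$ be an infinite cyclic covering, let $\tau$ generate its deck group, and let $0<\lambda<1$. We lift the foliation to $\tilde M$ and write $d$ for the exterior derivative along the leaves. A function, map or leafwise tensor $\sigma$ on $\tilde M$ has \emph{weight $k$} if $\tau^*\sigma=\lambda^k\sigma$.

\begin{thm}\label{thm:realization}
Suppose there is a smooth leafwise $(m-1)$--form $\beta$ of weight $m$ on $\tilde M$ such that $d\beta$ is a positive volume form on every leaf. Then there exist $N$, a proper real analytic embedding $u\colon\tilde M\to\R^N\setminus\{0\}$ of weight one, a real analytic, uniformly polyconvex integrand $\Phi$ on $\G(m,N)$, and a constant $m$--form $\omega$ on $\R^N$ such that
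$$\omega\leq\Phi\quad\text{on $\G(m,N)$,}$$
with equality exactly at the oriented tangent planes to the images of the leaves.
\end{thm}

The images of all leaves are thus calibrated, hence minimizing. The hypothesis is also necessary. Indeed, the standard primitive of $\omega$ with linear coefficients pulls back under $u$ to a form $\beta$ as in the theorem.

Several ingredients have precedents. Choosing a singular candidate first and then building a convex functional on its set of tangent planes is the method of \v{S}ver\'ak--Yan \cite{SvY00} and Mooney--Savin \cite{MS16} for variational integrals; compare Morgan's singular minimizing cone \cite{Morg91}. The statement of Theorem~\ref{thm:realization} is reminiscent of Sullivan's characterization of the foliations whose leaves are minimal for some Riemannian metric \cite{Sul79}. The surfaces in Theorem~\ref{thm:density} oscillate faster and faster as they approach the singular point. So do the counterexamples to unique continuation of Miller \cite{Mil74} and Iwaniec--Verchota--Vogel \cite{IVV02}, which solve elliptic equations with non-smooth coefficients. The new point here is that such a cascade of oscillations can be a leaf of a foliation of a \emph{closed} manifold. Its tangent planes then lie in a compact analytic submanifold of the Grassmannian, and a single analytic integrand can calibrate all of them.

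\subsection{Outline}
Section~\ref{sec:prelims} collects notation and standard facts. In Section~\ref{sec:position} we introduce submanifolds of the Grassmannian \emph{in convex position} and show that they are calibrated by smooth uniformly polyconvex integrands. In Section~\ref{sec:embedding} we construct a smooth embedding of $\tilde M$ whose leafwise tangent planes are in convex position. Its coordinates are local quadratic polynomials, which separate nearby planes, together with functions built from $\beta$, which separate distant ones. In Section~\ref{sec:analytic} we pass to the real analytic category and prove Theorem~\ref{thm:realization}. In Section~\ref{sec:examples} we apply it to a foliation associated with a hyperbolic toral automorphism, which yields Theorems~\ref{thm:density} and \ref{thm:plateau}, and to a closed surface of genus two, which yields Theorem~\ref{thm:genus}.

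\section{Preliminaries}\label{sec:prelims}

\subsection{Terminology}
We equip $\Lambda_m\R^N$ with its Euclidean norm $|\cdot|$ and identify constant $m$--forms with linear functions on it. Throughout, $N>m\geq2$, so $\G$ is a compact connected real analytic manifold on which $SO(N)$ acts transitively. Distances in $\G$ are measured with $|\cdot|$; they are comparable to intrinsic distances. For $A\subset\G$ we write $\pm A:=A\cup(-A)$. The letters $c$ and $C$ denote positive constants whose values may change, and $f\asymp g$ means $cg\leq f\leq Cg$.

\subsection{Linear algebra}
We will use two elementary facts.

\begin{lem}\label{lem:linalg}
Let $a_1,\dots,a_m,b$ be linear forms on $\R^N$ and let $\xi,P\in\G$.
\begin{enumerate}
 \item[(i)] If two of the $a_k$ vanish on the plane $P$ then
 $$|(a_1\wedge\dots\wedge a_m)(\xi)|\leq C\,|a_1|\cdots|a_m|\,|\xi-P|^2.$$
 \item[(ii)] Suppose that $(a_1\wedge\dots\wedge a_m)(\xi)\neq0$, and that this expression becomes zero whenever one of the factors is replaced by $b$. Then $b$ vanishes on the plane $\xi$.
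\end{enumerate}
\end{lem}

\begin{proof}
If a linear form $a$ vanishes on $P$ then its restriction to $\xi$ has norm at most $C|a||\xi-P|$. This gives (i). Statement (ii) is Cramer's rule, since the $a_k$ restrict to a basis of the dual of the plane $\xi$.
\end{proof}

\subsection{Integrands and currents}
We refer to \cite{Fed69} for integral currents, which are always compactly supported here. Let $\Phi=\Psi+c$ be $c$--convex, with $\Psi$ convex and homogeneous. Let $S$ be a flat $m$--disc and let $R$ be an integral current with $\partial R=\partial S$. Then $\int\vec R\,d\|R\|=\int\vec S\,d\|S\|$, and Jensen's inequality for $\Psi$ gives
$$\Phi(R)-\Phi(S)\geq c\,(\mass(R)-\mass(S)).$$
This is ellipticity in the sense of \cite[5.1.2]{Fed69}. Uniform polyconvexity is stable under small perturbations.

\begin{lem}\label{lem:open}
There is $\delta=\delta(m,N)>0$ with the following property. If $\Phi$ and $\Phi'$ are integrands, $\Phi$ is $c$--convex, and $\|\Phi'-\Phi\|_{C^2(\G)}\leq\delta c$, then $\Phi'$ is $\frac c2$--convex.
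\end{lem}

\begin{proof}
Extend $\Phi'-\Phi$ to the unit sphere of $\Lambda_m\R^N$ using a fixed tubular neighborhood and cut-off function, and then to a positively $1$--homogeneous function $e$. If $\delta$ is small then $\frac c2|\cdot|+e$ is convex. Adding a convex homogeneous extension of $\Phi-c$ gives one of $\Phi'-\frac c2$.
\end{proof}

Suppose that $\omega$ is a constant form with $\omega\leq\Phi$ on $\G$, and that $\omega(\vec T)=\Phi(\vec T)$ holds $\|T\|$--almost everywhere. Then $T$ is $\Phi$--minimizing, because $\partial S=\partial T$ implies
\begin{equation}\label{eq:calibration}
 \Phi(S)\geq S(\omega)=T(\omega)=\Phi(T).
\end{equation}

\subsection{Real analytic functions}
Let $X$ be a compact real analytic manifold. We need two consequences of Grauert's embedding theorem \cite{Gra58} and Cartan's Theorem A \cite{Car57}.
\begin{enumerate}
 \item[(A1)] Real analytic functions are dense in $C^\infty(X)$.
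 \item[(A2)] If $Y\subset X$ is a closed real analytic submanifold then there are finitely many real analytic functions on $X$ whose common zero set is $Y$ and whose differentials span the conormal space of $Y$ at each of its points.
\end{enumerate}

\section{Families of planes in convex position}\label{sec:position}

Let $\M\subset\G$ be a compact smooth submanifold without boundary. The following conditions will allow us to calibrate exactly the planes in $\M$.

\begin{defn}\label{def:position}
We say that $\M$ is in convex position if the following holds.
\begin{enumerate}
 \item[(a)] There is $C$ such that for every $P\in\M$ there is a constant $m$--form $\eta_P$ with $|\eta_P|\leq C$ and
 $$|\eta_P(\xi)|\leq C|\xi-P|^2\ \text{ for $\xi\in\G$},\qquad \eta_P(Q)\geq|Q-P|^2\ \text{ for $Q\in\M$}.$$
 \item[(b)] If $\mu$ is a finite Borel measure on $\M$ and $\xi=\int Q\,d\mu(Q)$ belongs to $\G$, then $\xi\in\M$.
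\end{enumerate}
\end{defn}

\begin{prop}\label{prop:integrand}
Let $\M$ be in convex position and let $\omega$ be a constant $m$--form which is positive on $\M$. Then there is a smooth, uniformly polyconvex integrand $\Phi$ such that $\Phi=\omega$ on $\M$ and
\begin{equation}\label{eq:nondegenerate}
 \Phi^2-\omega^2\geq c\,\dist(\cdot,\pm\M)^2\quad\text{on $\G$.}
\end{equation}
\end{prop}

Notice that $\M$ and $-\M$ are disjoint. Choose a smooth even function $D$ on $\G$ which equals $\dist(\cdot,\pm\M)^2$ near $\pm\M$ and is positive elsewhere, and set
$$\Phi_0:=|\omega|+D.$$
This integrand is smooth near $\pm\M$ and satisfies \eqref{eq:nondegenerate}. We first show that it has the required convexity near $\M$.

\begin{lem}\label{lem:support}
There are $c_0>0$ and an open neighborhood $U$ of $\M$, on which $\Phi_0$ is smooth, with the following property. For every $\xi_0\in U$ there is a constant $m$--form $\ell$ such that $\ell(\xi_0)=\Phi_0(\xi_0)$ and
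$$\Phi_0(\xi)-\ell(\xi)\geq c_0|\xi-\xi_0|^2\quad\text{for all $\xi\in\G$.}$$
\end{lem}

\begin{proof}
Let $P\in\M$ and $\xi\in\G$. Let $Q\in\M$ be a point nearest to $\xi$ and put $s:=|\xi-Q|$. By (a), the gradient of $\eta_P|_\G$ vanishes at $P$, so its norm at any $\zeta\in\G$ is at most $C|\zeta-P|$. Integrating along a geodesic from $Q$ to $\xi$ we get
$$\eta_P(\xi)\geq|Q-P|^2-Cs\,(|Q-P|+s)\geq\tfrac12|Q-P|^2-C's^2.$$
The continuous function $\Phi_0-\omega$ equals $s^2$ near $\M$ and is positive elsewhere, hence $\Phi_0(\xi)-\omega(\xi)\geq cs^2$. It follows that for a small $\varepsilon>0$, independent of $P$, the function $f_P:=\Phi_0-\omega+\varepsilon\eta_P$ satisfies
\begin{equation}\label{eq:fP}
 f_P(P)=0,\qquad f_P(\xi)\geq c_1|\xi-P|^2\quad\text{for all $\xi\in\G$,}
\end{equation}
where $c_1>0$ is also independent of $P$.

The functions $f_P$ are uniformly bounded in $C^3$ on a fixed neighborhood of $\M$. By \eqref{eq:fP} there is thus a radius $r_1>0$, independent of $P$, such that the intrinsic ball $B$ of radius $r_1$ about $P$ is convex and the Hessian of $f_P$ is at least $c_1$ on $B$. For $\xi_0\in B$ consider the linear function
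$$\ell'(\xi):=\big\langle f_P(\xi_0)\,\xi_0+\nabla f_P(\xi_0),\,\xi\big\rangle,$$
where $\nabla$ is the gradient on $\G$. It has the same value and the same gradient as $f_P$ at $\xi_0$, and $|\ell'|\leq C|\xi_0-P|$. Suppose that $|\xi_0-P|$ is smaller than a suitable constant, independent of $P$. Then the Hessian of $f_P-\ell'$ is at least $c_1/2$ on $B$, so $f_P-\ell'\geq\frac{c_1}4|\cdot-\xi_0|^2$ on $B$. Outside $B$ the function $f_P-\ell'$ is bounded below by a positive constant, by \eqref{eq:fP}. Hence $\ell:=\omega-\varepsilon\eta_P+\ell'$ is as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:integrand}]
We take a convex envelope and then smooth it away from $\pm\M$. For $0\leq c<\min\Phi_0$ and $\xi\in\Lambda_m\R^N$ define
$$\Psi_c(\xi):=\min\Big\{\int_\G(\Phi_0-c)\,d\mu\;:\;\text{$\mu$ a finite Borel measure on $\G$, }\int_\G\zeta\,d\mu(\zeta)=\xi\Big\}.$$
The minimum is attained by weak compactness, since $\Phi_0-c$ is bounded below by a positive constant. The function $\Psi_c$ is finite, even, convex and positively $1$--homogeneous, and $\Psi_c\leq\Phi_0-c$ on $\G$.

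Let $c\leq2c_0$, and let $\xi_0\in U$ and $\ell$ be as in Lemma~\ref{lem:support}. Since $|\xi-\xi_0|^2=2-2\langle\xi,\xi_0\rangle$ on $\G$, the linear function $\ell-c\langle\cdot,\xi_0\rangle$ is at most $\Phi_0-c$ on $\G$, with equality at $\xi_0$. It is therefore at most $\Psi_c$. Using evenness we conclude that
\begin{equation}\label{eq:envelope}
 \Psi_c+c=\Phi_0\quad\text{on $\pm U$.}
\end{equation}

Next, we have $\Psi_0\geq|\omega|$. Suppose that $\Psi_0(\xi)=\omega(\xi)$ for some $\xi\in\G$. A minimizing measure is then concentrated on $\{\Phi_0=\omega\}=\M$, and so $\xi\in\M$ by (b). Hence $\Psi_0>|\omega|$ on the compact set $\G\setminus\pm U$. Since $\Psi_c\geq(1-c/\min\Phi_0)\Psi_0$, we can fix a small $c>0$ such that the $c$--convex integrand $\Phi_1:=(\Psi_c+c)|_\G$ satisfies $\Phi_1>|\omega|$ on $\G\setminus\pm U$. By \eqref{eq:envelope}, this inequality holds on all of $\G\setminus\pm\M$.

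The smoothing follows the usual scheme for convex functions, compare \cite{Gho02}. Let $\varrho$ be a smooth probability density on $SO(N)$, supported near the identity, and put
$$\Phi_2(\xi):=\int_{SO(N)}\Phi_1(R\xi)\,\varrho(R)\,dR.$$
Then $\Phi_2$ is a smooth $c$--convex integrand. As the support of $\varrho$ shrinks, $\Phi_2$ converges to $\Phi_1$ uniformly on $\G$ and smoothly on compact subsets of $\pm U$. Fix an even smooth function $0\leq\chi\leq1$, compactly supported in $\pm U$ and equal to $1$ near $\pm\M$, and set
$$\Phi:=\Phi_2+\chi\cdot(\Phi_1-\Phi_2).$$
This is a smooth integrand which equals $\Phi_0$ wherever $\chi=1$. If the support of $\varrho$ is small enough then $\Phi$ is $\frac c2$--convex by Lemma~\ref{lem:open}, and $\Phi>|\omega|$ on the closure of $\{\chi<1\}$. This implies \eqref{eq:nondegenerate}.
\end{proof}

\section{Self-similar embeddings of foliations}\label{sec:embedding}

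Throughout this section, $M$, $\tilde M$, $\tau$, $\lambda$ and $\beta$ are as in Theorem~\ref{thm:realization}, and $\nu:=d\beta$. We fix an auxiliary Riemannian distance $d_M$ on $M$. If $u\colon\tilde M\to\R^N$ has weight one and is an immersion on the leaves, then the oriented tangent planes to the images of the leaves are invariant under $\tau$. They define the \emph{Gauss map} $P_u\colon M\to\G$.

\begin{prop}\label{prop:embedding}
There are $N$, a smooth injective immersion $u\colon\tilde M\to\R^N\setminus\{0\}$ of weight one, and a constant $m$--form $\omega$ such that $P_u$ is an embedding, $\M:=P_u(M)$ is in convex position, and $\omega>0$ on $\M$.
\end{prop}

The rest of the section is devoted to the proof. If $a_1,\dots,a_m$ are smooth functions of weight one on $\tilde M$ then
$$J(a_1,\dots,a_m):=\frac{da_1\wedge\dots\wedge da_m}{\nu}$$
is invariant under $\tau$, and we view it as a function on $M$.

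\subsection{The coordinate functions}
Let $n:=\dim M-m$. Choose finitely many evenly covered, positively oriented foliation charts $W_i\subset M$, with coordinates
$$(x,y)\in B^m(0,4)\times B^n(0,4),$$
in which the leaves are given by $y=\mathrm{const}$. Write $W_i(r):=\{|x|<r,\ |y|<r\}$. We may assume that the sets $W_i(1)$ cover $M$. If $n=0$ then $y$ is to be ignored.

Fix a lift of each $W_i$ to $\tilde M$ and identify $W_i$ with it. A smooth function with compact support in $W_i$ extends uniquely to a function of weight one which vanishes outside the $\tau$--orbit of this lift, and we use the same symbol for the extension. On the lift we have $dx_1\wedge\dots\wedge dx_m=g_i\,\nu$ with a smooth function $g_i>0$. We define three families of functions of weight one.

\emph{First family.} Using a partition of unity, write $\beta$ as a finite sum of forms supported over the sets $W_i(1)$. Expand each of them in the coordinates $x$, and multiply the coordinate functions by a cut-off function which is compactly supported in $W_i(1)$ and equals $1$ on the support of the form. This gives a finite sum $\beta=\sum_ja^j_1\,da^j_2\wedge\dots\wedge da^j_m$, where for each $j$ the functions $a^j_1,\dots,a^j_m$ have weight one and are supported over a single set $W_{i(j)}(1)$. Therefore
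\begin{equation}\label{eq:omega}
 \sum_jJ(a^j_1,\dots,a^j_m)=1.
\end{equation}

\emph{Second family.} Let $\theta\colon\R^n\to[0,1]$ be smooth, equal to $1$ exactly on $\{|y|\leq2\}$ and equal to $0$ on $\{|y|\geq3\}$. Let $h\colon[0,\infty)\to[0,\infty)$ be smooth with $h=0$ on $[0,2]$, $h'>0$ on $(2,\infty)$, and $h(s)=s$ for $s\geq3$. Define a smooth map $\psi_i\colon M\to M$ as the identity outside $W_i$ and by
$$\psi_i(x,y):=\Big(\theta(y)\,h(|x|)\frac{x}{|x|}+(1-\theta(y))\,x,\ y\Big)$$
on $W_i$. It preserves the leaves and is the identity outside $W_i(3)$. Its leafwise differential vanishes on $\overline{W_i(2)}$ and has positive determinant elsewhere. We lift $\psi_i$ to the map of $\tilde M$ which preserves each lift of $W_i$ and is the identity elsewhere. This lift commutes with $\tau$. The second family consists of the functions $a^j_k\circ\psi_i$ for all $i,j,k$. They satisfy
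\begin{equation}\label{eq:collapse}
 d(a^j_k\circ\psi_i)=0\quad\text{over $\overline{W_i(2)}$.}
\end{equation}
By \eqref{eq:omega}, we moreover have
\begin{equation}\label{eq:fi}
 f_i:=\sum_jJ(a^j_1\circ\psi_i,\dots,a^j_m\circ\psi_i)=\frac{\psi_i^*\nu}{\nu}.
\end{equation}
Thus $f_i\geq0$, the zero set of $f_i$ is $\overline{W_i(2)}$, and $f_i=1$ outside $W_i(3)$.

\emph{Third family.} Let $\chi_i$ be a smooth function with compact support in $W_i$ which equals $1$ on $W_i(3)$. The third family consists of the functions $[q]_i:=\chi_iq$, where $q$ is a polynomial of degree at most two in $(x,y)$.

Let $\V$ be the finite dimensional vector space spanned by the three families. Identify $\V^*$ with $\R^N$ by choosing a basis, and define $u\colon\tilde M\to\V^*$ by $u(p)(a):=a(p)$. Then $u$ is smooth and has weight one, and the elements of $\V$ are the linear forms on $\R^N$.

On $\tau^k(W_i(1))$ the functions $[1]_i$, $[x]_i$ and $[y]_i$ equal $\lambda^k$, $\lambda^kx$ and $\lambda^ky$. Hence $u$ is an immersion and omits $0$. It is also injective. Indeed, suppose $u(p)=u(p')$ with $p\in\tau^k(W_i(1))$. Then $[1]_i(p')\neq0$, so $p'$ lies over $W_i$. The quotients $[x]_i/[1]_i$ and $[y]_i/[1]_i$ show that $p$ and $p'$ have the same coordinates, and the value of $[1]_i$ then shows that they lie in the same lift.

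For $p\in M$ let $Q(p)\in\Lambda_m\R^N$ be the image under the differential of $u$ of the leafwise $m$--vector, at any lift of $p$, on which $\nu$ equals $1$. Thus $Q(p)$ is a non-zero simple $m$--vector, $P_u=Q/|Q|$, and
\begin{equation}\label{eq:pairing}
 (a_1\wedge\dots\wedge a_m)(Q(p))=J(a_1,\dots,a_m)(p)\quad\text{for $a_1,\dots,a_m\in\V$.}
\end{equation}
Define constant $m$--forms on $\R^N$ by
$$\omega:=\sum_ja^j_1\wedge\dots\wedge a^j_m,\qquad\omega_i:=\sum_j(a^j_1\circ\psi_i)\wedge\dots\wedge(a^j_m\circ\psi_i).$$
By \eqref{eq:omega} and \eqref{eq:fi} we have $\omega(Q(p))=1$ and $\omega_i(Q(p))=f_i(p)$. In particular, $\omega>0$ on $\M$.

\subsection{Separating the tangent planes}
We now verify condition (a). Fix $i$ and $p_0=(x^0,y^0)\in\overline{W_i(2)}$, and write $X_k:=x_k-x^0_k$ and $Y_l:=y_l-y^0_l$. Starting from the $m$--form $[x_1]_i\wedge\dots\wedge[x_m]_i$ we build $m+n$ new forms.
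\begin{itemize}
 \item For $k=1,\dots,m$ choose an index $k'\neq k$. Replace the $k$-th factor by $[X_k^2/2]_i$ and the $k'$-th factor by $[X_kX_{k'}]_i$.
 \item For $l=1,\dots,n$ replace the first factor by $[Y_lX_1]_i$ and the second by $[Y_lX_2]_i$.
\end{itemize}
On $W_i(3)$ the Jacobians of these $m$--tuples with respect to $x$ are $X_k^2$ and $Y_l^2$, respectively. Let $\sigma_{i,p_0}$ be the sum of the $m+n$ forms. By \eqref{eq:pairing},
\begin{equation}\label{eq:variance}
 \sigma_{i,p_0}(Q(p))=g_i(p)\,|p-p_0|^2\quad\text{for $p\in W_i(3)$,}
\end{equation}
where $|p-p_0|$ is the Euclidean distance in the chart. The forms $\sigma_{i,p_0}$ are uniformly bounded.

\begin{lem}\label{lem:condition-a}
The Gauss map $P_u$ is an embedding, and $\M$ satisfies condition {\rm (a)} of Definition~\ref{def:position}.
\end{lem}

\begin{proof}
Given $p_0\in M$, choose $i$ with $p_0\in W_i(1)$ and set
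$$\eta:=\sigma_{i,p_0}+K\omega_i.$$
Here $K$ is a constant, independent of $p_0$, which exceeds $1+\sup_M|\sigma_{i,p_0}(Q)|$. Outside $W_i(3)$ we have $f_i=1$ and hence $\eta(Q(p))\geq1$. On $W_i(3)$ we use \eqref{eq:variance} and $f_i\geq0$. Since $|Q|$ is bounded, we obtain
$$\eta(P_u(p))\geq c\,d_M(p,p_0)^2\quad\text{for all $p\in M$.}$$

Each summand of $\sigma_{i,p_0}$ has two quadratic factors, and their leafwise differentials vanish at $p_0$. By \eqref{eq:collapse}, the same is true of all factors of each summand of $\omega_i$. As linear forms on $\R^N$, these factors vanish on the plane $P_u(p_0)$. Lemma~\ref{lem:linalg}(i) therefore gives
$$|\eta(\xi)|\leq C|\xi-P_u(p_0)|^2\quad\text{for all $\xi\in\G$.}$$
The constants do not depend on $p_0$. The two inequalities together show that $|P_u(p)-P_u(p_0)|\geq c\,d_M(p,p_0)$, so $P_u$ is an embedding. As $P_u$ is Lipschitz, a fixed multiple of $\eta$ satisfies (a) at $P=P_u(p_0)$.
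\end{proof}

\subsection{Simple averages of tangent planes}
The next lemma gives condition (b) and completes the proof of Proposition~\ref{prop:embedding}.

\begin{lem}\label{lem:condition-b}
Let $\mu$ be a finite Borel measure on $M$ such that $\xi:=\int Q\,d\mu$ belongs to $\G$. Then $\mu$ is concentrated at one point.
\end{lem}

\begin{proof}
We first localize $\mu$ to a chart. Since $\omega(\xi)=\mu(M)>0$, there is $j$ with $(a^j_1\wedge\dots\wedge a^j_m)(\xi)\neq0$. Put $i:=i(j)$, and let $b$ be any of the functions $a^{j'}_{k'}\circ\psi_i$. Replace one of the functions $a^j_1,\dots,a^j_m$ by $b$. The resulting $m$--tuple has $J=0$ on $W_i(1)$, by \eqref{eq:collapse}. It also has $J=0$ outside $W_i(1)$, because $m\geq2$ and the remaining functions are supported over $W_i(1)$. By \eqref{eq:pairing}, the wedge product of this tuple vanishes on $\xi$. Lemma~\ref{lem:linalg}(ii) shows that $b$ vanishes on the plane $\xi$. This holds for every factor of every summand of $\omega_i$, so
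$$\int_Mf_i\,d\mu=\omega_i(\xi)=0.$$
Consequently, $\mu$ is concentrated on $\overline{W_i(2)}$.

This set is convex in the chart. Let $p_0\in\overline{W_i(2)}$ be the barycenter of the measure $g_i\,\mu$, and let $X$ and $Y$ be the coordinates centered at $p_0$, as above. We have
$$([x_1]_i\wedge\dots\wedge[x_m]_i)(\xi)=\int g_i\,d\mu>0.$$
Let $q$ be a homogeneous quadratic polynomial in $(X,Y)$. If the $k$-th factor is replaced by $[q]_i$ then this expression becomes $\int(\partial q/\partial x_k)\,g_i\,d\mu$. The integral is zero, because $\partial q/\partial x_k$ is linear in $(X,Y)$. By Lemma~\ref{lem:linalg}(ii), the form $[q]_i$ vanishes on the plane $\xi$. Each summand of $\sigma_{i,p_0}$ has a factor of this kind, and so \eqref{eq:variance} yields
$$\int g_i(p)\,|p-p_0|^2\,d\mu(p)=\sigma_{i,p_0}(\xi)=0.$$
Thus $\mu$ is concentrated at $p_0$.
\end{proof}

\section{Real analytic approximation}\label{sec:analytic}

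We now combine the two previous sections. The embedding of Proposition~\ref{prop:embedding} involves cut-off functions, but the conclusion of Proposition~\ref{prop:integrand} is stable enough to remove them.

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Let $u_0$, $\omega$ and $\M_0=P_{u_0}(M)$ be given by Proposition~\ref{prop:embedding}, and let $\hat\Phi$ be the integrand which Proposition~\ref{prop:integrand} associates with $\M_0$ and $\omega$. The function $E_0:=\hat\Phi^2-\omega^2$ is smooth and even. It vanishes on $\pm\M_0$ and is at least $c\dist(\cdot,\pm\M_0)^2$.

There is a real analytic function $t\colon\tilde M\to\R$ with $t\circ\tau=t+1$. To obtain one, take a smooth function $t_0$ with this property, approximate $e^{2\pi it_0}\colon M\to\C$ using (A1), and lift the argument of the approximation. Now $\lambda^{-t}u_0$ descends to $M$. Approximating it by means of (A1), we obtain real analytic maps $u$ of weight one such that $\lambda^{-t}u$ is arbitrarily close to $\lambda^{-t}u_0$ in $C^\infty(M,\R^N)$.

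The map $u_0$ descends to an embedding of the compact manifold $M$ into the quotient of $\R^N\setminus\{0\}$ by the dilation with factor $\lambda$. Embeddings of compact manifolds are stable, so the same is true of $u$ if the approximation is good enough. Since also
\begin{equation}\label{eq:size}
 |u|\asymp\lambda^t,
\end{equation}
it follows that $u$ is a proper embedding of $\tilde M$ into $\R^N\setminus\{0\}$. Its Gauss map $P_u$ is real analytic and $C^\infty$--close to $P_{u_0}$. Hence $\M:=P_u(M)$ is a closed real analytic submanifold of $\G$ on which $\omega>0$. There is a diffeomorphism $\Theta$ of $\G$ which is $C^\infty$--close to the identity, commutes with $\xi\mapsto-\xi$, and maps $\M$ onto $\M_0$. The even function $E_1:=E_0\circ\Theta$ is then $C^2$--close to $E_0$, vanishes on $Y:=\pm\M$, and satisfies $E_1\geq c\dist(\cdot,Y)^2$.

Let $\gamma_1,\dots,\gamma_s$ be real analytic functions on $\G$ as in (A2) for the submanifold $Y$. Both $E_1$ and its differential vanish on $Y$. Taylor's formula and a partition of unity therefore give smooth functions $b_{kl}$ on $\G$ with
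$$E_1=\sum_{k,l}b_{kl}\,\gamma_k\gamma_l.$$
Replace the $b_{kl}$ by real analytic approximations, and let $E$ be the even part of the resulting function. Then $E$ is real analytic and as close to $E_1$ in $C^2$ as we wish. Moreover, $E-E_1$ and its differential vanish on $Y$, so that
$$|E-E_1|\leq C\|E-E_1\|_{C^2}\dist(\cdot,Y)^2.$$
We may thus assume that $E$ vanishes on $Y$ and is positive elsewhere. Finally, set
$$\Phi:=\sqrt{\omega^2+E}.$$
This is a real analytic integrand, and $\omega\leq\Phi$ with equality exactly on $\M$. If both approximations are good enough then $\Phi$ is $C^2$--close to $\hat\Phi=\sqrt{\omega^2+E_0}$, and hence uniformly polyconvex by Lemma~\ref{lem:open}.
\end{proof}

\section{Construction of the minimizers}\label{sec:examples}

We begin with the foliation used for Theorem~\ref{thm:density}. Let
$$A:=\begin{pmatrix}2&1\\1&1\end{pmatrix}.$$
This matrix is symmetric with eigenvalues $e^{\pm\kappa}$ for some $\kappa>0$, so its real powers $A^t$ are defined. It acts on the torus $\mathbb T^2=\R^2/\Z^2$. Let $S^1\subset\R^2$ be the unit circle and set
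$$\tilde M:=(\mathbb T^2\times S^1)^{m-1}\times\R,\qquad\tau\big((z_k,\vartheta_k)_k,\,t\big):=\Big(\Big(Az_k,\frac{A\vartheta_k}{|A\vartheta_k|}\Big)_k,\,t+1\Big),$$
where $k=1,\dots,m-1$. The quotient $M:=\tilde M/\langle\tau\rangle$ is a closed real analytic manifold. We foliate $\tilde M$ by the sets
$$\big\{\big((z_k+s_k\vartheta_k,\vartheta_k)_k,\,t\big)\;:\;s_1,\dots,s_{m-1},t\in\R\big\}.$$
The leafwise $1$--forms $ds_k$ and $dt$ are globally defined and closed, and they satisfy $\tau^*ds_k=|A\vartheta_k|\,ds_k$ and $\tau^*dt=dt$. We orient the leaves by $-dt\wedge ds_1\wedge\dots\wedge ds_{m-1}$. The oriented foliation descends to $M$. Notice that the leafwise forms $|A^{-t}\vartheta_k|\,ds_k$ are invariant under $\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Define $\lambda\in(0,1)$ by
\begin{equation}\label{eq:lambda}
 \lambda^{m-\alpha}\,e^{(m-1)\kappa}=1,
\end{equation}
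and consider the leafwise form
$$\beta:=b\,ds_1\wedge\dots\wedge ds_{m-1},\qquad b:=\lambda^{mt}\prod_{k=1}^{m-1}|A^{-t}\vartheta_k|.$$
It has weight $m$. Since $|\partial_t\log|A^{-t}\vartheta||\leq\kappa$ for every $\vartheta\in S^1$, we have
$$\partial_t\log b\leq m\log\lambda+(m-1)\kappa=\alpha\log\lambda<0.$$
Thus $d\beta$ is positive on the leaves, and Theorem~\ref{thm:realization} provides $u$, $\Phi$ and $\omega$.

Let $L$ be the leaf on which $\vartheta_k=(1,0)$ and $z_k\in(\R/\Z)\times\{0\}$ for all $k$. It is a closed submanifold of $\tilde M$, diffeomorphic to $(\R/\Z)^{m-1}\times\R$. Put $L_+:=L\cap\{t\geq0\}$. The leafwise metric induced by $u$ has weight two, and so does
$$\lambda^{2t}\Big(dt^2+\sum_k|A^{-t}\vartheta_k|^2\,ds_k^2\Big).$$
As $M$ is compact, these two metrics are comparable. The vector $(1,0)$ is not an eigenvector of $A$, so $|A^{-t}(1,0)|\asymp e^{\kappa t}$ for $t\geq0$. Hence the metric induced by $u$ on $L_+$ is comparable to
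\begin{equation}\label{eq:metric}
 \lambda^{2t}\big(dt^2+e^{2\kappa t}(ds_1^2+\dots+ds_{m-1}^2)\big).
\end{equation}
By \eqref{eq:lambda}, the volume element of this metric is $\lambda^{\alpha t}\,ds\,dt$. In particular, $u(L_+)$ has finite volume. Let $T$ be the rectifiable current given by integration over $u(L_+)$. Since $u$ is a proper embedding into $\R^N\setminus\{0\}$, we have $\spt T=u(L_+)\cup\{0\}$, and (ii) holds with $\Gamma:=u(L\cap\{t=0\})$. By \eqref{eq:size}, the preimage of $B(0,r)$ in $L_+$ lies between two sets of the form $\{\lambda^t\leq cr\}$ and $\{\lambda^t\leq Cr\}$. Integrating the volume element gives (iii).

It remains to compute the boundary of $T$. The currents $T_j$ given by $u(L\cap\{0\leq t\leq j\})$ converge to $T$ in mass. With suitable orientations we have $\partial T_j=\Gamma-\Gamma_j$, where $\Gamma_j:=u(L\cap\{t=j\})$. The cycle $\Gamma_j$ lies in $B(0,C\lambda^j)$ and has mass at most $C\lambda^{(\alpha-1)j}$, by \eqref{eq:metric}. It therefore bounds a cone of mass at most $C\lambda^{\alpha j}$, and so $\Gamma_j\to0$ as currents. Thus $\partial T=\Gamma$, which proves (i) and shows that $T$ is an integral current. We have $\omega(\vec T)=\Phi(\vec T)$ almost everywhere, so $T$ is $\Phi$--minimizing by \eqref{eq:calibration}.
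\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
Take the example above with $m=2$ and any $\alpha\in(0,2)$. With the metric induced by $u$, the half-open annulus $L_+$ is a Riemann surface with real analytic boundary. It is quasiconformally equivalent to $L_+$ with the metric \eqref{eq:metric}. The substitution $t'=\int_0^te^{-\kappa r}\,dr$ shows that the latter is conformal to the flat cylinder $(\R/\Z)\times[0,1/\kappa)$, which has finite modulus. Hence there are $\rho\in(0,1)$ and a conformal real analytic diffeomorphism $v$ from $\{\rho<|z|\leq1\}$ onto $u(L_+)$.

As $|z|\to\rho$ we have $t\to\infty$ and thus $v(z)\to0$. Extend $v$ by $0$ to $\{|z|\leq\rho\}$. The extension is continuous. Its Dirichlet energy on the annulus is $2\mass(T)<\infty$, and it is the limit in $W^{1,2}$ of the Lipschitz maps $(1-\varepsilon/|v|)_+\,v$ as $\varepsilon\to0$. So $v$ belongs to $\Lambda(\D,\Gamma)$, is weakly conformal, and satisfies $\Phi(v)=\Phi(T)=T(\omega)$.

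Let $w\in\Lambda(\D,\Gamma)$. The trace of $w$ is continuous and of bounded variation. By Stokes' theorem, $\int_\D w^*\omega$ equals the integral of a primitive of $\omega$ along this trace, which is $\pm T(\omega)$. Since $\Phi$ is even we have $\Phi\geq|\omega|$, and therefore $\Phi(w)\geq T(\omega)=\Phi(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Let $M$ be a closed oriented hyperbolic surface of genus two, foliated by a single leaf. Let $\tilde M$ be the infinite cyclic covering obtained by cutting $M$ along a non-separating simple closed geodesic and gluing copies end to end. Fix any $\lambda\in(0,1)$.

Forms of weight two on $\tilde M$ are the same as forms on $M$ with values in a flat real line bundle $\mathcal L$ with non-trivial holonomy. By Poincar\'e duality, $H^2(M;\mathcal L)$ is dual to $H^0(M;\mathcal L^*)=0$. So any positive area form of weight two on $\tilde M$ equals $d\beta$ for some $\beta$ of weight two, and Theorem~\ref{thm:realization} applies.

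A lift of the geodesic divides $\tilde M$ into two closed halves. Let $L_+$ be the one with $\tau(L_+)\subset L_+$. Then $L_+=\bigcup_{j\geq0}\tau^j(F)$, where $F$ is a compact surface of genus one with two boundary components, and
$$u(L_+)=\bigcup_{j\geq0}\lambda^j\,u(F).$$
This is an embedded real analytic surface with infinitely many handles in every neighborhood of $0$, and its area in $B(0,r)$ is comparable to $r^2$ for small $r$. The curves separating consecutive pieces have lengths tending to zero. Thus integration over $u(L_+)$ defines an integral current $T$ whose boundary is the real analytic Jordan curve $u(\partial L_+)$. It is $\Phi$--minimizing by \eqref{eq:calibration}.
\end{proof}

\begin{rmrk}
We have not shown that $T$ is the only minimizer with its boundary. This can be arranged if the integrand is allowed to depend smoothly on the position. Let $f\geq0$ be a bounded smooth function on $\R^N$ whose zero set is $\spt T$. By \eqref{eq:calibration}, the current $T$ minimizes the elliptic integrand $(1+f(x))\,\Phi(\xi)$, and every minimizer with the same boundary is supported in $\spt T$. By the constancy theorem such a minimizer equals $T$.
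\end{rmrk}

\begin{thebibliography}{99}

\bibitem{All74}
W.~K. Allard.
\newblock A characterization of the area integrand.
\newblock In {\em Symposia Mathematica, Vol. XIV}, pages 429--444. Academic Press, London, 1974.

\bibitem{Alm68}
F.~J. Almgren, Jr.
\newblock Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure.
\newblock {\em Ann. of Math. (2)}, 87:321--391, 1968.

\bibitem{BI12}
D.~Burago and S.~Ivanov.
\newblock Minimality of planes in normed spaces.
\newblock {\em Geom. Funct. Anal.}, 22:627--638, 2012.

\bibitem{Car57}
H.~Cartan.
\newblock Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes.
\newblock {\em Bull. Soc. Math. France}, 85:77--99, 1957.

\bibitem{Cha88}
S.~X.-D. Chang.
\newblock Two-dimensional area minimizing integral currents are classical minimal surfaces.
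\newblock {\em J. Amer. Math. Soc.}, 1:699--778, 1988.

\bibitem{CR23}
P.~Creutz and M.~Romney.
\newblock The branch set of minimal disks in metric spaces.
\newblock {\em Int. Math. Res. Not. IMRN}, 2023.

\bibitem{DL}
C.~De~Lellis.
\newblock The regularity theory for the area functional (in geometric measure theory).
\newblock {\em arXiv:2110.11324}, 2021.

\bibitem{DR26}
A.~De~Rosa.
\newblock Lectures on existence and regularity of anisotropic minimal surfaces.
\newblock {\em arXiv:2608.10275}, 2026.

\bibitem{Fed69}
H.~Federer.
\newblock {\em Geometric measure theory}.
\newblock Springer-Verlag, New York, 1969.

\bibitem{FW21}
M.~Fitzi and S.~Wenger.
\newblock Area minimizing surfaces of bounded genus in metric spaces.
\newblock {\em J. Reine Angew. Math.}, 770:87--112, 2021.

\bibitem{Gho02}
M.~Ghomi.
\newblock The problem of optimal smoothing for convex functions.
\newblock {\em Proc. Amer. Math. Soc.}, 130:2255--2259, 2002.

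\bibitem{Gra58}
H.~Grauert.
\newblock On {L}evi's problem and the imbedding of real-analytic manifolds.
\newblock {\em Ann. of Math. (2)}, 68:460--472, 1958.

\bibitem{HvdM03}
S.~Hildebrandt and H.~von~der Mosel.
\newblock Plateau's problem for parametric double integrals. {I}. {E}xistence and regularity in the interior.
\newblock {\em Comm. Pure Appl. Math.}, 56:926--955, 2003.

\bibitem{IVV02}
T.~Iwaniec, G.~C. Verchota, and A.~L. Vogel.
\newblock The failure of rank-one connections.
\newblock {\em Arch. Ration. Mech. Anal.}, 163:125--169, 2002.

\bibitem{Jos85}
J.~Jost.
\newblock Conformal mappings and the {P}lateau-{D}ouglas problem in {R}iemannian manifolds.
\newblock {\em J. Reine Angew. Math.}, 359:37--54, 1985.

\bibitem{LW17}
A.~Lytchak and S.~Wenger.
\newblock Area minimizing discs in metric spaces.
\newblock {\em Arch. Ration. Mech. Anal.}, 223:1123--1182, 2017.

\bibitem{LW18}
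A.~Lytchak and S.~Wenger.
\newblock Intrinsic structure of minimal discs in metric spaces.
\newblock {\em Geom. Topol.}, 22:591--644, 2018.

\bibitem{Mil74}
K.~Miller.
\newblock Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with {H}\"older continuous coefficients.
\newblock {\em Arch. Rational Mech. Anal.}, 54:105--117, 1974.

\bibitem{MS16}
C.~Mooney and O.~Savin.
\newblock Some singular minimizers in low dimensions in the calculus of variations.
\newblock {\em Arch. Ration. Mech. Anal.}, 221:1--22, 2016.

\bibitem{Morg91}
F.~Morgan.
\newblock The cone over the {C}lifford torus in $\R^4$ is $\Phi$-minimizing.
\newblock {\em Math. Ann.}, 289:341--354, 1991.

\bibitem{Mor48}
C.~B. Morrey, Jr.
\newblock The problem of {P}lateau on a {R}iemannian manifold.
\newblock {\em Ann. of Math. (2)}, 49:807--851, 1948.

\bibitem{Pham}
D.~Pham.
\newblock A monotonicity formula for anisotropic minimal hypersurfaces.
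\newblock {\em arXiv:2601.08942}, 2026.

\bibitem{SU82}
J.~Sacks and K.~Uhlenbeck.
\newblock Minimal immersions of closed {R}iemann surfaces.
\newblock {\em Trans. Amer. Math. Soc.}, 271:639--652, 1982.

\bibitem{SSA77}
R.~Schoen, L.~Simon, and F.~J. Almgren, Jr.
\newblock Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals.
\newblock {\em Acta Math.}, 139:217--265, 1977.

\bibitem{SY79}
R.~Schoen and S.-T. Yau.
\newblock Existence of incompressible minimal surfaces and the topology of three-dimensional manifolds with nonnegative scalar curvature.
\newblock {\em Ann. of Math. (2)}, 110:127--142, 1979.

\bibitem{SW}
E.~Soultanis and S.~Wenger.
\newblock Area minimizing surfaces in homotopy classes in metric spaces.
\newblock {\em arXiv preprint}, 2020.

\bibitem{Sul79}
D.~Sullivan.
\newblock A homological characterization of foliations consisting of minimal surfaces.
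\newblock {\em Comment. Math. Helv.}, 54:218--223, 1979.

\bibitem{SvY00}
V.~\v{S}ver\'ak and X.~Yan.
\newblock A singular minimizer of a smooth strongly convex functional in three dimensions.
\newblock {\em Calc. Var. Partial Differential Equations}, 10:213--221, 2000.

\end{thebibliography}

\end{document}
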